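\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\ww}{\langle w\rangle}
\numberwithin{equation}{section}

\title[The Landau equation with hard potentials and bounded data]{Existence, uniqueness and non-uniqueness for the Landau equation with hard potentials and bounded initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inhomogeneous Landau equation on the torus with hard potentials or Maxwell molecules, $\gamma\in[0,1]$. We construct local classical solutions from measurable data that are positive on some ball and bounded by a multiple of $\vv^{-q}$, for any $q>5+\gamma$. The theorem of Snelson and Taylor [arXiv:2407.10293] required sub-exponential decay.

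We then answer the uniqueness question left open in that work. If the initial data has no vacuum and $q>13$, the solution is unique, with no continuity assumption on the data. If vacuum is allowed, uniqueness is false: for every $\alpha<1$ there is a compactly supported $C^\alpha$ initial density, whose mass density vanishes only on one plane, that gives rise to two solutions, both smooth for positive times.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Cauchy problem for the Landau equation
\begin{equation}\label{e:main}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\qquad x\in\T^3=\R^3/\mathbb Z^3,\quad v\in\R^3,
\end{equation}
where $f(t,x,v)\geq0$ is a particle density and
\[
Q(g,f)=\nabla_v\cdot\int_{\R^3}a(v-w)\,[g(w)\nabla f(v)-f(v)\nabla g(w)]\dd w,\qquad a(z)=|z|^\gamma\big(|z|^2I-z\otimes z\big).
\]
Throughout, $\gamma\in[0,1]$. A constant factor in $a$ can be removed by rescaling $f$.

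For this range of $\gamma$, large-data solutions were first constructed by Chaturvedi \cite{Ch}, in an exponentially weighted $H^{10}$ space. Snelson and Taylor \cite{ST} removed the regularity assumption. They obtained smooth solutions when $e^{\rho\vv^\beta}f_0$ is bounded, for suitable $\beta\geq\gamma$, and $f_0$ is positive on a ball. When $\gamma=1$ they also needed $f_0$ to have no vacuum. They proved uniqueness for data that is H\"older continuous and has no vacuum, and left the remaining cases open. Three questions remain.
\begin{enumerate}
\item Is polynomial decay enough for existence, as it is for soft potentials?
\item Does uniqueness hold without continuity of the data?
\item Does uniqueness hold in the presence of vacuum?
\end{enumerate}
We show that the answers are yes, yes, and no.

\subsection{Main results}

Let $Y=\partial_t+v\cdot\nabla_x$, $\vv=\sqrt{1+|v|^2}$, and $\|f\|_{L^p_q}=\|\vv^qf\|_{L^p(\T^3\times\R^3)}$. A function $u$ is \emph{classical} on a set if $u$, $\nabla_vu$, $D_v^2u$ and $Yu$ are continuous there. A \emph{solution} on $[0,T]$ with data $f_0$ is a function $f\geq0$ that is classical and satisfies \eqref{e:main} for $0<t\le T$, such that
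\[
\sup_{t,x}\int_{\R^3}\vv^{2+\gamma}f\dd v<\infty,\qquad f(t)\to f_0\ \text{ in }L^1_{\rm loc}\text{ as }t\to0 .
\]

\begin{theorem}\label{t:existence}
Let $q>5+\gamma$ and $0\leq f_0\in L^\infty_q$. Assume that for some $\delta,r>0$ and $(x_m,v_m)$,
\begin{equation}\label{e:ball}
f_0\geq\delta\quad\text{on }B_r(x_m)\times B_r(v_m).
\end{equation}
Then there is a solution on $[0,T]$, with $T=c(\gamma,q)/\|f_0\|_{L^\infty_q}$, such that $\|f(t)\|_{L^\infty_q}\leq2\|f_0\|_{L^\infty_q}$. It is strictly positive for $t>0$. If $\gamma>0$, then for $t>0$ it is $C^\infty$ with Gaussian decay in $v$. If $\gamma=0$, it is $C^\infty$ for $t>0$ provided $f_0$ decays faster than every power of $\vv$.
\end{theorem}

The range of $q$ is the natural one, since the diffusion matrix $a*f_0$ is infinite for $f_0=\vv^{-5-\gamma}$. The case $\gamma=1$ needs no additional hypothesis.

\begin{theorem}\label{t:uniqueness}
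Let $q>13$ and $0\le f_0\in L^\infty_q$. Assume there are $\delta,r,R>0$ such that
\begin{equation}\label{e:novac}
\text{for every }x_m\in\T^3\text{ there is }v_m\in B_R\text{ for which \eqref{e:ball} holds.}
\end{equation}
Then any two solutions with data $f_0$ agree on their common interval of existence.
\end{theorem}

Condition \eqref{e:novac} is the no-vacuum hypothesis of \cite[Theorem 1.2]{ST}. The next theorem shows that it cannot be dropped, even for H\"older continuous data.

\begin{theorem}\label{t:non}
Let $\mu>1$ and $0<\alpha<\frac{\mu-1}{\mu+3}$. Let $0\le G\in C_c^\infty(B_2)$ be nonzero, and set
\[
F_*(x,v)=|\sin\pi x_2|^\mu\,G(v).
\]
There is $f_0\geq F_*$, supported in $\{|v|\leq2\}$ and as close to $F_*$ in $C^\alpha(\T^3\times\R^3)$ as we wish, for which \eqref{e:main} has two solutions on some interval $[0,T]$ that differ at arbitrarily small times. Both solutions are continuous up to $t=0$, are positive and $C^\infty$ for $t>0$, and are bounded in $L^\infty_q$ for every $q$.
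\end{theorem}

We add some comments.
\begin{itemize}
\item Taking $\mu$ large gives every H\"older exponent $\alpha<1$. Taking $\mu$ close to $1$ shows that a mass density vanishing on one plane, barely faster than linearly, can already destroy uniqueness. The data may be arbitrarily small.
\item We do not claim that the exponent $13$ is optimal, and uniqueness for $5+\gamma<q\leq13$ is not decided here. Neither is uniqueness for Lipschitz data with vacuum, or for vanishing of order $\mu\leq1$. We also do not remove \eqref{e:ball} from Theorem \ref{t:existence}.
\end{itemize}

\subsection{Related work}

For soft potentials, existence for $L^\infty_q$ data is due to Henderson, Snelson and Tarfulea \cite{HST}. For hard potentials, Golding, Henderson and Silvestre \cite{GHS} recently proved an a priori estimate in $L^\infty_q$, with the same threshold $5+\gamma$. They noted that a local theory with polynomial weights was missing and suggested that such an estimate could provide one. Our decay estimate is a simple linear counterpart of theirs. See \cite{LLX} for the Boltzmann equation with hard potentials.

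The large-data uniqueness theorems for \eqref{e:main} that we know of all require continuity. For soft potentials without vacuum, the H\"older condition of \cite{HST} was weakened to a logarithmic modulus in $v$ by Henderson and Wang \cite{HW}. Wang \cite{W} then treated uniformly continuous solutions in $L^\infty_{44}$. Alonso, Gualdani and Sun \cite{AGS} proved uniqueness for related equations with added viscosity, and suggested that bounded solutions of the Landau equation may be unique. See also \cite{DS} for the non-cutoff Boltzmann equation. For $\gamma\in[0,1]$, Theorems \ref{t:uniqueness} and \ref{t:non} show that the answer depends on the presence of vacuum.

We know of no earlier example of non-uniqueness for \eqref{e:main}. For the hard-sphere Boltzmann equation, non-unique renormalized solutions with data of finite entropy were announced in \cite{OAI}. A chain of interactions running from small scales to large ones also underlies the Navier--Stokes example of Coiculescu and Palasek \cite{CP}. Our use of phase-space stripes that come into focus at prescribed times is borrowed from plasma echoes, as in \cite{Bed}.

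\subsection{Difficulties and proof strategy}

\subsubsection{Existence}
The zeroth-order coefficient of $Q$ grows like $\vv^\gamma$, and in \cite{ST} this growth is absorbed by a time-dependent exponential weight. On the barrier $\vv^{-q}$, however, the tangential diffusion produces a negative term of the same order, which dominates when $q>3+\gamma$. The same effect generates moments in the homogeneous theory \cite{DV}. To spread positivity we alternate free flight and acceleration, as in \cite{HSTB,ST}. We use many short flights rather than one long flight, and this covers $\gamma=1$.

\subsubsection{Uniqueness}
The difference $h=f-g$ of two solutions is forced by $\nabla_v\cdot((a*h)\nabla_vf)$. For bounded data, $\|\nabla_vf(t)\|_{L^\infty}$ need not be square integrable near $t=0$, so Gr\"onwall's inequality is unavailable. But $a*h$ is a velocity average. We show that its squared $L^2$ norm over $[0,t]$ gains a factor $t^{3/2}$. This beats our bound $|\nabla_vf|^2\lesssim t^{-3/2+2\alpha_0}$, in which $\alpha_0>0$ comes from the De Giorgi theorem.

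\subsubsection{Non-uniqueness}
We add to $F_*$ a sequence of cold beams accumulating at $\{x_2=0\}$, with alternating velocities $\pm e_2$. Collisions inside a beam are weak because the relative velocities are small. Beam $n$ crosses beam $n+1$ at time $t_n$ and then crosses beam $n-1$ at the later time $t_{n-1}$, where $t_n\to0$. Each beam is finely striped in $(x_1,v_1)$, in such a way that at time $t_n$ the stripes of beam $n$ fit into the gaps of beam $n+1$.

Two consistent histories result. If the gaps of beam $n+1$ are empty, beam $n$ passes through almost untouched and keeps its own gaps. If they are filled, beam $n$ diffuses in $v_1$, and its gaps are filled when it reaches beam $n-1$. We select a history by leaving open or filling the gaps of beam $N$, and then let $N\to\infty$. The weak background $F_*$ erases the stripes that are no longer needed, which lets us compute the density of each beam accurately.

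\subsection{Notation}
We write
\[
Q(g,f)=\tr(\bar a^gD_v^2f)+\bar c^gf=\nabla_v\cdot(\bar a^g\nabla_vf+\bar b^gf),
\]
where, with convolutions taken in $v$,
\[
\bar a^g=a*g,\qquad \bar b^g=-\nabla_v\cdot\bar a^g=2(|z|^\gamma z)*g,\qquad \bar c^g=\nabla_v\cdot\bar b^g=2(\gamma+3)|z|^\gamma*g .
\]
Set $A(v)=\vv^\gamma(\vv^2I-v\otimes v)$, so that $\xi\cdot A\xi=\vv^\gamma(|\xi|^2+|v\times\xi|^2)$ and $I\le A\le\vv^3I$. H\"older norms are Euclidean. We fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and put $\chi_R(v)=\chi(v/R)$.

\subsection{Outline of the paper}
Section \ref{s:prelim} collects preliminary facts. Sections \ref{s:decay} and \ref{s:lower} prove upper and lower bounds. The three theorems are proved in Sections \ref{s:existence}, \ref{s:uniqueness} and \ref{s:non}. Appendix \ref{s:a} proves the regularity estimate.

\section{Preliminaries and known results}\label{s:prelim}

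\subsection{Coefficient bounds}
Parts (a) and (b) of the next lemma are standard; see \cite{Sn,ST}.

\begin{lemma}\label{l:abc}
Let $g=g(v)$ satisfy $\int\vv^{2+\gamma}|g|\leq K$, and let $\rho=\int g$.
\begin{enumerate}
\item[(a)] We have $|\xi\cdot\bar a^g\xi|+|\nabla_v(\xi\cdot\bar a^g\xi)|\leq CK\,\xi\cdot A\xi$, $|\bar b^g|\leq CK\vv^{1+\gamma}$ and $|\bar c^g|\leq CK\vv^\gamma$.
\item[(b)] If $g\geq\delta1_{B_r(v_0)}$ with $|v_0|\le R$, then $\bar a^g\geq\lambda A$ for some $\lambda=\lambda(\gamma,\delta,r,R)>0$.
\item[(c)] For $\omega=\vv^p$ with $p\in\R$, both $\tr(\bar a^gD^2\omega)$ and $\bar b^g\cdot\nabla\omega$ are of the form $(2p\rho\vv^\gamma+O(K))\,\omega$. Also $\bar c^g=2(\gamma+3)\rho\vv^\gamma+O(K)$. The implied constants depend only on $p$ and $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\xi\cdot a(z)\xi=|z|^\gamma|z\times\xi|^2$, and the gradient of this function is at most $C|z|^\gamma|z\times\xi||\xi|$. Part (a) follows from $|v-w|\le 2\vv\ww$ and $|(v-w)\times\xi|\leq|v\times\xi|+|w||\xi|$.

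For (b), choose a ball $B_{r/4}(v')\subset B_r(v_0)$ at distance at least $r/4$ from $v$. On this ball $|v-w|\geq c\vv$, and the mean of $|(v-w)\times\xi|^2$ equals $|(v-v')\times\xi|^2+cr^2|\xi|^2$.

For (c), the inequality $\big||v-w|-\vv\big|\leq2\ww$ gives the formula for $\bar c^g$. It also shows that $\tr\bar a^g$ and $\bar b^g\cdot v$ both equal $2\rho\vv^{\gamma+2}+O(K\vv^{\gamma+1})$. By (a), $|v\cdot\bar a^gv|\leq CK\vv^{\gamma+2}$. Now use $\gamma\leq1$ together with
\[
\nabla\omega=p\,\omega\vv^{-2}v,\qquad D^2\omega=p\,\omega\big(\vv^{-2}I+(p-2)\vv^{-4}v\otimes v\big).\qedhere
\]
\end{proof}

\subsection{Comparison principle}
Let $g\geq0$ satisfy
\begin{equation}\label{e:K}
\sup_{t,x}\int\vv^{2+\gamma}g\dd v\leq K .
\end{equation}
Let $w$ be continuous for $t>t_0$, and suppose that on $\{w>0\}$ it is classical and satisfies $Yw\leq Q(g,w)+s$. For smooth convex $\Psi$ vanishing near $(-\infty,0]$, we have
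\[
Y\Psi(w)\leq\tr(\bar a^gD^2_v\Psi(w))+\Psi'(w)(\bar c^gw+s).
\]
Multiply by $\chi_R$, integrate by parts, and let $\Psi(w)\to w_+$. For $R\geq1$ this gives
\begin{equation}\label{e:kato}
\begin{split}
\frac{\dd}{\dd t}\iint w_+\chi_R&\leq\iint w_+\big(\tr(\bar a^gD^2\chi_R)-2\bar b^g\cdot\nabla\chi_R\big)+\iint|s|\chi_R\\
&\leq CK\iint_{R\leq|v|\leq2R}\vv^\gamma w_++\iint|s|\chi_R .
\end{split}
\end{equation}
Letting $R\to\infty$ proves the following.

\begin{lemma}\label{l:comp}
Suppose in addition that $s=0$, that $\vv^\gamma w_+$ is integrable in $(t,x,v)$, and that $w_+(t)\to0$ in $L^1_{\rm loc}$ as $t\downarrow t_0$. Then $w\leq0$. The same holds for $x\in\R^3$ if $w_+$ has bounded support.
\end{lemma}

\subsection{Approximate solutions}
For $\eps\in(0,1)$, let $\vartheta_\eps(t,x,v)$ be a smooth probability density supported in $[\eps,2\eps]\times B_\eps\times B_\eps$. An \emph{$\eps$-solution} with data $0\leq f_0\in C_c^\infty$ is a function $f$ with
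\begin{equation}\label{e:approx}
Yf=\chi_{4/\eps}\,Q(g,f)\ \text{ for }t>0,\qquad g=\vartheta_\eps*(\chi_{1/\eps}f),\qquad f=f_0\ \text{ for }t\leq0 .
\end{equation}
Because of the time delay, this is a linear problem on each interval of length $\eps$. It is degenerate parabolic with smooth coefficients, and only a bounded set of velocities is involved. By Oleinik's theory \cite[Section 3.2]{SV}, it has a global smooth solution that obeys the maximum principle. By a \emph{$0$-solution} we mean a solution of \eqref{e:main}, and in that case $g=f$.

\subsection{Regularity estimates}
Let $Q_r=(-r^2,0]\times B_{r^3}\times B_r$. We use two local estimates. The first is the H\"older estimate of Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. The second is the Schauder estimate \cite{Man,HS}; see \cite{PRS} for solutions that are only known to be classical.

\begin{theorem}\label{t:local}
Let $u$ be a bounded classical solution of $Yu=\tr(\tilde aD_v^2u)+s$ in $Q_1$, where $\Lambda^{-1}I\leq\tilde a\leq\Lambda I$ and $|\nabla_v\tilde a|\leq\Lambda$.
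\begin{enumerate}
\item[(a)] There are $\alpha\in(0,1)$ and $C$, depending only on $\Lambda$, with $\|u\|_{C^\alpha(Q_{1/2})}\leq C(\|u\|_{L^\infty(Q_1)}+\|s\|_{L^\infty(Q_1)})$.
\item[(b)] If $\|\tilde a\|_{C^\alpha(Q_1)}\leq\Lambda$ for some $\alpha\in(0,1)$, then the $C^{\alpha/3}(Q_{1/2})$ norms of $\nabla_vu$, $D_v^2u$ and $Yu$ are at most $C(\Lambda,\alpha)(\|u\|_{L^\infty(Q_1)}+\|s\|_{C^\alpha(Q_1)})$.
\end{enumerate}
\end{theorem}

The following consequence is proved in Appendix \ref{s:a}.

\begin{proposition}\label{p:reg}
Let $q>5+\gamma$ and $t_0\leq1$. Let $f$ be a solution with $f\leq L\vv^{-q}$ and $\bar a^f\geq\lambda A$ for $0<t\le t_0$.
\begin{enumerate}
\item[(a)] There are $\alpha_0\in(0,1/4)$ and $C$, depending only on $\gamma,q,L,\lambda$, such that
\[
|\nabla_vf(t,x,v)|\leq Ct^{-3/4+\alpha_0}\vv^{3/2-q},\qquad 0<t\le t_0 .
\]
\item[(b)] On each compact subset of $(0,t_0]\times\T^3\times\R^3$, the functions $f$, $\nabla_vf$, $D_v^2f$ and $Yf$ satisfy H\"older bounds depending only on that set and on $\gamma,q,L,\lambda$.
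\end{enumerate}
Part (b) also holds for $\eps$-solutions with $f\le L\vv^{-q}$ and $\bar a^g\geq\lambda A$, once $\eps$ is small in terms of the compact set. In either case it holds as well for any classical solution $0\leq u\leq f$ of the linear equation with the same coefficients.
\end{proposition}

\section{Decay estimates for large velocity}\label{s:decay}

If $g\geq0$ satisfies \eqref{e:K} and $q\geq4$, then Lemma \ref{l:abc}(c) gives
\begin{equation}\label{e:super}
Q(g,\vv^{-q})=\big(-2(q-3-\gamma)\rho\vv^\gamma+O(K)\big)\vv^{-q}\leq C_qK\vv^{-q}.
\end{equation}

\begin{proposition}\label{p:decay}
Let $g\ge0$ satisfy \eqref{e:K} and let $q\geq4$. Let $u\geq0$ be a classical solution of $Yu=Q(g,u)$ on $(0,T]$, with $\sup_{t,x}\int\vv^{\gamma}u\dd v<\infty$ and $u(t)\to u_0$ in $L^1_{\rm loc}$.
\begin{enumerate}
\item[(a)] $\|u(t)\|_{L^\infty_q}\leq e^{C_qKt}\|u_0\|_{L^\infty_q}$.
\item[(b)] If $u_0=0$ for $|v|\geq3$, and $u\leq\delta$ on $(0,t]\times\T^3\times\{|v|=3\}$, then $u(t)\leq4^q\delta e^{C_qKt}\vv^{-q}$ for $|v|\geq3$.
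\item[(c)] If $u_0$ is continuous with compact support, then $u$ is continuous up to $t=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{e:super}, $\Theta=e^{C_qKt}\vv^{-q}$ is a supersolution. For (a), apply Lemma \ref{l:comp} to $u-\|u_0\|_{L^\infty_q}\Theta$. For (b), apply it to $(u-4^q\delta\Theta)_+1_{|v|>3}$.

For (c), let $\phi\in C_c^\infty(\T^3\times\R^3)$. Then $|Y\phi-Q(g,\phi)|\leq C_\phi\vv^{-q}$, so Lemma \ref{l:comp} gives
\[
|u-\phi|\leq(\|u_0-\phi\|_{L^\infty_q}+C_\phi t)\,\Theta .
\]
Let $t\to0$, and then let $\phi\to u_0$.
\end{proof}

\section{Lower bounds}\label{s:lower}

The first lemma describes free flight. It is a version of \cite[Lemma 3.1]{HSTB} and \cite[Lemma 4.1]{ST}.

\begin{lemma}\label{l:flight}
Let $f$ be an $\eps$-solution, $\eps\geq0$, with $g$ satisfying \eqref{e:K}. Suppose $f(t_0)\geq\delta$ on $B_r(x_0)\times B_{r'}(v_0)$, where $\eps(|v_0|+r')\leq1$. Then for $\tau\geq0$ we have $f(t_0+\tau)\geq\delta\psi$, where
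\[
\psi=1-\frac{|v-v_0|^2}{r'^2}-\frac{|x-x_0-\tau v|^2}{r^2}-\Lambda\Big(\frac{\tau}{r'^2}+\frac{\tau^3}{r^2}\Big),\qquad\Lambda=C_0K(1+|v_0|+r')^3,
\]
and $C_0$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
We have $Y\psi=-\Lambda(r'^{-2}+3\tau^2r^{-2})$ and $D_v^2\psi=-2(r'^{-2}+\tau^2r^{-2})I$. Where $\psi>0$, we have $2\tr\bar a^g\leq\Lambda$ and $\bar c^g\psi\geq0$, so $Y\psi\leq Q(g,\psi)$. Apply Lemma \ref{l:comp} to $\delta\psi-f$.
\end{proof}

\begin{theorem}\label{t:lower}
Let $f_j$ be $\eps_j$-solutions on $[0,T]$, where $0\leq\eps_j\to0$. Suppose that the functions $g_j$ satisfy \eqref{e:K}, and the data satisfy \eqref{e:ball}, uniformly in $j$. Then on each compact subset of $(0,T]\times\T^3\times\R^3$, the $f_j$ have a common positive lower bound for large $j$.
\end{theorem}

\begin{proof}
Let $U$ be the set of points of $(0,T]\times\T^3\times\R^3$ that have a relative neighborhood on which such a bound holds. It suffices to show that every point belongs to $U$.

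\emph{Step 1: if $(t_0,x_0,v_0)\in U$, then $(t_0,x_0,v_1)\in U$ for every $v_1$.} There are $r,\delta>0$ such that, for large $j$, both $f_j$ and $g_j$ are at least $\delta$ when $|t-t_0|,|x-x_0|,|v-v_0|\leq r$. By Lemma \ref{l:abc}(b), $\bar a^{g_j}\geq\lambda I$ for these $(t,x)$ and all $v$.

Let $t_1=t_0-\tau$ and $\bar v(t)=v_0+(t-t_1)(v_1-v_0)/\tau$. For $t_1\leq t\leq\min\{T,t_0+\tau\}$, put
\[
\psi=1-\frac{|x-x_0|^2+|v-\bar v(t)|^2}{r^2}-L(t-t_1).
\]
On $\{\psi>0\}$ the velocities are bounded independently of $\tau$. We can therefore fix $L$, independent of $\tau$, such that $v\cdot\nabla_x\psi-\tr(\bar a^{g_j}D^2_v\psi)\leq L$ there. Then fix $\tau=\min\{r,1/(2L)\}$. On $\{\psi>0\}$, the function $\phi=e^{-M(t-t_1)}\psi_+^2$ satisfies
\[
Y\phi-Q(g_j,\phi)\leq e^{-M(t-t_1)}\big(-M\psi^2+2\psi|\bar v'||\nabla_v\psi|-2\lambda|\nabla_v\psi|^2\big),
\]
which is nonpositive for large $M$. Lemma \ref{l:comp} gives $f_j\geq\delta\phi$. Since $\psi(t_0,x_0,v_1)\geq1/2$, the claim follows.

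\emph{Step 2: spreading in $x$.} Let $P(t)=\{x:\{(t,x)\}\times\R^3\subset U\}$, and let $r\leq r_*:=1/(300C_0K)$. We claim that
\begin{equation}\label{e:double}
\overline B_r(x_0)\subset P(t_0)\quad\Longrightarrow\quad\overline B_{2r}(x_0)\subset P(t_0+\tau)\quad\text{for }0<\tau\leq\min\{2r,T-t_0\}.
\end{equation}
Let $|x_1-x_0|\le2r$, $v_0=(x_1-x_0)/\tau$ and $r'=2r/\tau\geq1$. By compactness, the $f_j(t_0)$ have a common positive lower bound on $B_r(x_0)\times B_{r'}(v_0)$ for large $j$. In Lemma \ref{l:flight} we have $\Lambda\leq27C_0Kr'^3$, so that
\[
\psi(t_0+\tau,x_1,v_0)\geq1-27C_0K(2r+8r)>0 .
\]
Thus $(t_0+\tau,x_1,v_0)\in U$, and Step 1 gives \eqref{e:double}.

By \eqref{e:ball}, Lemma \ref{l:flight} and Step 1, there are $r\leq r_*$ and $\tau_0>0$ such that $\overline B_r(x_m)\subset P(t)$ for $0<t\leq\tau_0$. By \eqref{e:double} and induction on $k$, we have $\overline B_{kr}(x_m)\subset P(t)$ whenever $0<t\leq\min\{T,\tau_0+2(k-1)r\}$. Taking $k$ large finishes the proof.
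\end{proof}

\section{Existence}\label{s:existence}

We isolate the compactness argument, because it is used again in Section \ref{s:non}.

\begin{proposition}\label{p:compact}
Let $f_j$ be $\eps_j$-solutions on $[0,T]$, where $0\leq\eps_j\to0$. Assume $f_j\leq L\vv^{-q}$ for some $q>5+\gamma$. Assume also that the data satisfy \eqref{e:ball} uniformly and converge to $f_0$ in $L^1_{\rm loc}$. Then a subsequence converges, locally uniformly for $t>0$, to a solution with data $f_0$. This solution is positive for $t>0$.
\end{proposition}

\begin{proof}
Fix $t_0>0$. By Theorem \ref{t:lower} and Lemma \ref{l:abc}(b), $\bar a^{g_j}\geq\lambda(t_0)A$ on $[t_0,T]$ for large $j$. By Proposition \ref{p:reg}(b), applied on translated time intervals, a subsequence converges locally uniformly for $t>0$ together with $\nabla_vf_j$, $D_v^2f_j$ and $Yf_j$. The coefficients converge by dominated convergence. Hence the limit $f$ is positive and solves \eqref{e:main}.

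For $\phi\in C_c^\infty$ and large $j$, we apply \eqref{e:kato} to $\pm(f_j-\phi)$ and obtain
\[
\iint|f_j(t)-\phi|\chi_R\leq\iint|f_j(0)-\phi|\chi_R+C_{\phi,R}\,t .
\]
Let $j\to\infty$, then $t\to0$, and then $\phi\to f_0$. This shows that $f(t)\to f_0$ in $L^1_{\rm loc}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:existence}]
Let $f^\eps$ solve \eqref{e:approx}, with data $f_0^\eps$ obtained from $f_0$ by mollification and velocity cutoff. Then
\[
L_\eps:=\|f^\eps_0\|_{L^\infty_q}\leq(1+C\eps)\|f_0\|_{L^\infty_q},
\]
and for small $\eps$ the data satisfy \eqref{e:ball} with $r/2$ in place of $r$.

Suppose $f^\eps\leq2L_\eps\vv^{-q}$ up to time $k\eps$. Since $q>5+\gamma$, \eqref{e:K} holds with $K=CL_\eps$ up to time $(k+1)\eps$. The upper bound in \eqref{e:super} survives multiplication by $\chi_{4/\eps}$. The maximum principle therefore gives $f^\eps\leq L_\eps e^{CL_\eps t}\vv^{-q}$ up to time $(k+1)\eps$. By induction, $f^\eps\leq2L_\eps\vv^{-q}$ on $[0,T]$ with $T=c/\|f_0\|_{L^\infty_q}$. Proposition \ref{p:compact} now provides a positive solution with the stated bound.

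It remains to prove smoothness. On $[t_0,T]$, the mass density of $f$ is bounded above and below, and its entropy density and its moment of order $2+\gamma$ are bounded above. For $\gamma>0$, every bounded solution with these properties is $C^\infty$ with Gaussian decay after time $t_0$, by \cite[Theorem 1.1 and Corollary 1.2]{Sn}. For $\gamma=0$ and rapidly decaying data, $f$ decays rapidly by Proposition \ref{p:decay}(a). The Schauder bootstrap of \cite{HS} loses only finitely many moments at each step, so it applies as in \cite[Section 5]{ST}.
\end{proof}

The construction also yields a decomposition that we need later.

\begin{lemma}\label{l:split}
If $f_0=\sum_iF_i$ is a finite sum of nonnegative functions, then the solution constructed above can be written as $f=\sum_if_i$. Here $f_i\geq0$ is classical for $t>0$, solves $Yf_i=Q(f,f_i)$, and satisfies $f_i(t)\to F_i$ in $L^1_{\rm loc}$.
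\end{lemma}

\begin{proof}
Solve the linear equation in \eqref{e:approx}, with the same $g$, starting from the regularization of each $F_i$. These solutions are nonnegative and sum to $f^\eps$. Pass to the limit as in Proposition \ref{p:compact}, using the last sentence of Proposition \ref{p:reg}.
\end{proof}

\section{Uniqueness}\label{s:uniqueness}

We begin with a short-time velocity averaging lemma, in the tradition of \cite{GLPS,Bou}. The proof uses the standard device of comparing with the Kolmogorov operator, as in \cite{GIMV}.

\begin{lemma}\label{l:avg}
Let $t\leq1$. Suppose $u\in C([0,t];L^2_2)$ satisfies $u(0)=0$ and $Yu=\nabla_v\cdot J_1+J_0$. Then
\[
\int_0^t\Big\|\int u\dd v\Big\|_{L^2(\T^3)}^2\dd s\leq Ct^{3/2}\int_0^t\big(\|\nabla_vu\|_{L^2_2}^2+\|J_1\|_{L^2_2}^2+\|J_0\|_{L^2_2}^2\big)\dd s .
\]
\end{lemma}

\begin{proof}
Assume the right side is finite, and put $J=J_1-\nabla_vu$. Then $(Y-\Delta_v)u=\nabla_v\cdot J+J_0$. Take the Fourier transform in $(x,v)$, with dual variables $(k,\eta)$, and integrate along characteristics:
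\[
\hat u(s,k,0)=\int_0^se^{-|k|^2\tau^3/3}\big(i\tau k\cdot\hat J+\hat J_0\big)(s-\tau,k,\tau k)\dd\tau .
\]
Since $H^2(\R^3)\subset L^\infty$, the term containing $J_0$ satisfies the desired bound, with $t^2$ in place of $t^{3/2}$.

The other term vanishes when $k=0$. For $k\neq0$ we have
\[
\int_0^s\tau^2|k|^2e^{-2|k|^2\tau^3/3}\dd\tau\leq\min\{1,|k|^2t^3\}\leq|k|t^{3/2}.
\]
By Cauchy--Schwarz, the square of that term, integrated over $s\in[0,t]$, is at most
\[
|k|t^{3/2}\int_0^t\int_0^\infty|\hat J(s,k,\tau k)|^2\dd\tau\dd s\leq Ct^{3/2}\int_0^t\|\hat J(s,k,\cdot)\|_{H^2(\R^3)}^2\dd s .
\]
In the last step we restricted an $H^2(\R^3)$ function to a line. Summing in $k$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:uniqueness}]
Let $f$ and $g$ be solutions on $[0,T]$ with data $f_0$. By Proposition \ref{p:decay}(a), $f,g\leq L\vv^{-q}$ for some $L$. Moreover, $\bar a^f,\bar a^g\geq\lambda A$ on $(0,T]$ for some $\lambda>0$. For small times this follows from \eqref{e:novac}, Lemma \ref{l:flight} and Lemma \ref{l:abc}(b). For the remaining times it follows from Theorem \ref{t:lower}, applied to a constant sequence.

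We show that $h=f-g$ vanishes on an interval $[0,\tau]$, with $\tau$ depending only on $\gamma,q,L,\lambda$. Repeating the argument then proves the theorem. All constants below depend only on these four quantities, and $t\leq\min\{1,T\}$.

\emph{Step 1: energy estimates.} If $Yu=Q(g,u)+\nabla_v\cdot F$ and $\omega=\omega(v)$, then
\begin{equation}\label{e:energy}
\begin{split}
\frac12\frac{\dd}{\dd t}\iint\omega u^2+\iint\omega\,\nabla_vu\cdot\bar a^g\nabla_vu
&=\iint u^2\Big(\frac12\tr(\bar a^gD^2\omega)-\bar b^g\cdot\nabla\omega+\frac12\bar c^g\omega\Big)\\
&\qquad-\iint F\cdot\nabla_v(\omega u).
\end{split}
\end{equation}
For $\omega=\vv^p$ with $p\geq4$, Lemma \ref{l:abc}(c) shows that the expression in parentheses equals
\[
\big((3+\gamma-p)\rho\vv^\gamma+O(1)\big)\omega\leq C\omega,\qquad \rho=\int g\dd v .
\]
We use $p=14$ and $p=20$. These weights are justified by inserting $\chi_R$, because $\vv^{21}(f^2+g^2)$ is integrable.

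Applying \eqref{e:energy} with $p=20$ to the equation for $f$ gives $\int_0^T\|\nabla_vf\|_{L^2_{10}}^2\dd t<\infty$. The difference satisfies
\[
Yh=Q(g,h)+\nabla_v\cdot F,\qquad F=\bar a^h\nabla_vf+\bar b^hf .
\]
Since $|\bar a^h|\leq C\vv^3$ and $|\bar b^h|\le C\vv^2$, the quantity
\[
E(t)=\int_0^t\|F\|_{L^2_7}^2\dd s
\]
is finite. Also $h(t)\to0$ in $L^2_7$ as $t\to0$. Now \eqref{e:energy} with $p=14$ and Gr\"onwall's inequality give
\begin{equation}\label{e:hE}
\sup_{s\leq t}\|h(s)\|_{L^2_7}^2+\int_0^t\|A^{1/2}\nabla_vh\|_{L^2_7}^2\dd s\leq CE(t).
\end{equation}

\emph{Step 2: averaging.} Write $Yh=\nabla_v\cdot J$, where $J=\bar a^g\nabla_vh+\bar b^gh+F$. Then
\[
|J|\leq C\vv^{3/2}|A^{1/2}\nabla_vh|+C\vv^2|h|+|F|,
\]
so \eqref{e:hE} gives $\int_0^t\|J\|_{L^2_5}^2\dd s\leq CE(t)$.

Fix $v$ and let $\varphi(w)=a_{ij}(v-w)$. Then $|\varphi|+|\nabla\varphi|\leq C\vv^3\ww^3$. Apply Lemma \ref{l:avg}, in the velocity variable $w$, to $u=\varphi h$ with $J_1=\varphi J$ and $J_0=-\nabla\varphi\cdot J$. The result is
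\begin{equation}\label{e:ah}
\int_0^t\|\bar a^h(s,\cdot,v)\|_{L^2(\T^3)}^2\dd s\leq Ct^{3/2}\vv^6E(t).
\end{equation}

\emph{Step 3: conclusion.} Combining \eqref{e:ah} with Proposition \ref{p:reg}(a), we get
\[
\int_{t/2}^t\|\bar a^h\nabla_vf\|_{L^2_7}^2\dd s\leq Ct^{2\alpha_0}E(t)\int_{\R^3}\vv^{14+6+3-2q}\dd v\leq Ct^{2\alpha_0}E(t),
\]
because $q>13$. Since $E$ is nondecreasing, we can sum this over the intervals $[2^{-i-1}t,2^{-i}t]$. By Cauchy--Schwarz, $\|\bar b^hf\|_{L^2_7}\leq C\|h\|_{L^2_7}$. Together with \eqref{e:hE}, these bounds give
\[
E(t)\leq C(t^{2\alpha_0}+t)E(t).
\]
Hence $E(\tau)=0$ for a small $\tau$ depending only on $C$ and $\alpha_0$. By \eqref{e:hE}, $h=0$ on $[0,\tau]$.
\end{proof}

\section{Non-uniqueness}\label{s:non}

\subsection{The initial data}
Let $\beta=(\mu+1)/2>1$. By the hypothesis on $\alpha$, we can fix $\kappa\in(0,1/100)$ with
\begin{equation}\label{e:kappa}
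\alpha(\beta+1)<\beta-1-11\kappa .
\end{equation}
Define
\begin{gather*}
s_n=e^{-n^3},\qquad t_n=\tfrac12(s_n+s_{n+1}),\qquad 1/p_n=\lceil e^{-n^2}s_n^{-\beta-1}\rceil,\qquad\sigma_n=(-1)^n,\\
R_n=s_n^{1+4\kappa},\qquad u_n=s_n^{\beta-3\kappa},\qquad\eta_n=s_n^{5\kappa},\qquad d_n=s_n^{\beta-5\kappa/2},\\
I_n=n^3(p_{n-2}/s_{n-2})^2,\qquad\rho_n=I_n/R_n,\qquad\lambda_n=\rho_n/(u_n\eta_n^2).
\end{gather*}
Beam $n$ will have thickness $R_n$ and velocity spreads $(u_n,\eta_n,\eta_n)$. Its height will be $\lambda_n$, its density $\rho_n$, and its mass per unit area $I_n$.

For fixed $k$ we have $s_{n\pm k}=s_n^{1+o(1)}$ as $n\to\infty$. Since $\mu+1=2\beta$,
\begin{equation}\label{e:powers}
p_n=s_n^{\beta+1+o(1)},\quad I_n=s_n^{2\beta+o(1)},\quad\rho_n=s_n^{\mu-4\kappa+o(1)},\quad\lambda_n=s_n^{\beta-1-11\kappa+o(1)}.
\end{equation}
Every positive power of $s_n$ is $o(e^{-Cn^2})$ for every $C$. For large $n$, we also have
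\begin{equation}\label{e:ratios}
\frac{s_n}{s_{n-1}}\leq e^{-2n^2},\qquad\frac{p_{n+1}}{p_n}\leq e^{-4n^2},\qquad\frac{I_{n+1}}{I_n}\leq e^{-4n^2},\qquad\frac{\lambda_{n+1}}{\lambda_n}=o(1).
\end{equation}

Fix $0\leq\phi\in C_c^\infty(-1,1)$ with $\phi(0)=\int\phi=1$. Fix smooth $1$-periodic functions $S,H\geq0$, each of mean $1$, whose supports are at distance at least $1/4$. We take $x_2\in[-1/2,1/2]$ and define
\begin{gather*}
\Phi_n(t,x,v)=\phi\Big(\frac{x_2-\sigma_n(t-s_n)}{R_n}\Big)\phi\Big(\frac{v_1}{u_n}\Big)\phi\Big(\frac{v_2-\sigma_n}{\eta_n}\Big)\phi\Big(\frac{v_3}{\eta_n}\Big),\\
\xi^n(t,x,v)=\frac{x_1+(t_n-t)v_1}{p_n},\qquad F_n=\lambda_n\,\Phi_n\,S(\xi^n)\,H(\xi^{n-1})\big|_{t=0}.
\end{gather*}
The function $F_n$ is periodic in $x_1$ because $1/p_n$ and $1/p_{n-1}$ are integers. The initial data is
\[
f_0=F_*+\sum_{n\geq n_0}F_n ,
\]
where $n_0$ is large. We have $\|F_n\|_{C^\alpha}\leq C\lambda_np_n^{-\alpha}$. By \eqref{e:kappa} and \eqref{e:powers}, the series converges in $C^\alpha$, and its sum tends to zero as $n_0\to\infty$.

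Let $H_0=H$ and $H_1\equiv1$. For $\theta\in\{0,1\}$ and $N>n_0$, we modify $f_0$ in two ways: we delete the $F_n$ with $n>N$, and we replace $H$ by $H_\theta$ in $F_N$. For either value of $\theta$, the modified data converge uniformly to $f_0$ as $N\to\infty$.

Let $f=f^{\theta,N}$ be the solution given by Theorem \ref{t:existence} with $q=10$. It exists on an interval $[0,T]$ independent of $\theta$, $N$ and $n_0$, and we may assume $s_{n_0-5}\leq T$. By Lemma \ref{l:split},
\[
f=f_*+\sum_{n=n_0}^Nf_n .
\]
By Proposition \ref{p:decay}, each term is continuous up to $t=0$, and $f_n\leq C\lambda_n\vv^{-10}$. We write $\bar a=\bar a^f$ and fix $M=2\mu+10$. From now on, constants are independent of $\theta$, $n$, $N$ and $n_0$, and we increase $n_0$ finitely many times.

\subsection{Backward paths}
We use a stochastic representation of the solution, as was done for lower bounds in \cite{HSTm}. Fix $(t,x,v)$ with $|v|\leq3$. Let $(X_s,V_s)$, with $s$ decreasing from $t$ to $0$, be the backward diffusion from this point. That is, $X_s=x-\int_s^tV$, and as $s$ decreases, $V$ is a continuous martingale starting at $v$ with quadratic covariation density $2\bar a(s,X_s,V_s)$. We stop the path if $|V|$ reaches $4$. Such a process exists because $\bar a$ is continuous \cite[Chapter 6]{SV}.

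If $u$ is $f_*$ or one of the $f_n$, It\^o's formula shows that $u(s,X_s,V_s)\exp(\int_s^t\bar c^f)$ is a martingale. To justify the formula, mollify $u$ in $(t,x)$; this commutes with $Y$ and $\nabla_v$.

We write $[Z]$ for the total quadratic variation of a continuous scalar martingale $Z$. If $[Z]\leq\Sigma$, then $Z$ moves a distance $d$ with probability at most $2e^{-d^2/(2\Sigma)}$ \cite[Chapter IV]{RY}. Since $|\bar a|\leq C$ for $|v|\le4$, it follows that $\sup_s|V_s-v|\leq t^{1/3}$ with probability $1-O(t^M)$.

Let $\mathcal G$ be any event of probability $1-O(t^M)$ on which the path is not stopped. Then for $0\le t'\leq t$,
\begin{equation}\label{e:FK}
u(t,x,v)=(1+O(t))\,\E\big[1_{\mathcal G}\,u(t',X_{t'},V_{t'})\big]+O(t^M\|u\|_{L^\infty}).
\end{equation}

We apply this to $f_*$ with $t'=0$, and use Proposition \ref{p:decay}(b) for $|v|\geq3$. For $t\leq s_{n_0-5}$ we obtain
\begin{equation}\label{e:bg}
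f_*=|\sin\pi(x_2-tv_2)|^\mu G(v)+O\big(t^{1/3}(t+|x_2|)^\mu\vv^{-10}\big).
\end{equation}

We also need the following standard fact.

\begin{lemma}\label{l:heat}
Let $Z$ be a continuous martingale starting at $z$, with $[Z]$ bounded and final value $Z_{\rm end}$. Let $W$ be smooth and $1$-periodic with mean $1$. For every constant $\Sigma\geq0$,
\[
\E W(Z_{\rm end})=W(z)+O(\E[Z])\qquad\text{and}\qquad\E W(Z_{\rm end})=1+O\big(e^{-\Sigma}+\E|[Z]-\Sigma|\big).
\]
\end{lemma}

\begin{proof}
By the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY}, $Z_{\rm end}=B_{[Z]}$, where $B$ is a Brownian motion starting at $z$ and $[Z]$ is a stopping time for $B$. By It\^o's formula,
\[
|\E W(B_{[Z]})-\E W(B_\Sigma)|\leq\tfrac12\|W''\|_{L^\infty}\E|[Z]-\Sigma|.
\]
The first claim is the case $\Sigma=0$. The second follows because Fourier series give $\E W(B_\Sigma)=1+O(e^{-\Sigma})$.
\end{proof}

\subsection{Confinement of the beams}
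For $m\leq n$, define the box
\[
\mathcal B_{n,m}(t)=\big\{(x,v):|x_2-\sigma_n(t-s_n)|\leq2R_m,\ |v_1|\leq2u_m,\ |v_2-\sigma_n|\leq2\eta_m,\ |v_3|\leq2\eta_m\big\}.
\]

\begin{lemma}\label{l:confine}
Let $n_0\leq m\leq N$ and $t\leq s_{m-5}$.
\begin{enumerate}
\item[(a)] $|\bar a(t,x,v)|\leq s_m^{\mu-9\kappa/2}$ whenever $|x_2|\leq20s_{m-5}$ and $|v|\leq4$.
\item[(b)] A path starting at time $t$ with $|x_2|\leq10s_{m-5}$ and $|v|\le3$ satisfies $\sup_s|V_s-v|<d_m$ with probability $1-O(t^M)$.
\item[(c)] For $m\le n\le N$, we have $f_n(t)\leq C\lambda_n\big(1_{\mathcal B_{n,m}(t)}+t^M\vv^{-10}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use a continuity argument in time, for all $m$ simultaneously. First we show that if (a) holds up to some time, then so do (b) and (c). Then we show that (c) implies (a) with an extra factor $1/2$. This suffices, because (c) holds at $t=0$, $\bar a$ is continuous, and there are finitely many $m$.

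Assume (a). A path as in (b) stays in $\{|x_2|\leq20s_{m-5}\}$, so $[V_i]\leq2ts_m^{\mu-9\kappa/2}$ for each $i$. Since $t^{1+\kappa/4}\leq s_m$,
\[
\frac{d_m^2}{t\,s_m^{\mu-9\kappa/2}}=\frac{s_m^{1-\kappa/2}}{t}\geq t^{-\kappa/4}.
\]
The exponential inequality now gives (b).

We have $d_m\ll u_m\leq\eta_m$ and $s_{m-5}\eta_m\ll R_m$. Hence a path with $\sup_s|V_s-v|<d_m$ that ends in the support of $f_n(0)$ must have started in $\mathcal B_{n,m}(t)$. An unstopped path starting from $|x_2|>10s_{m-5}$ cannot reach that support at all. So \eqref{e:FK} gives (c) for $|v|\leq3$, and Proposition \ref{p:decay}(b) gives it for $|v|\geq3$.

Now assume (c), and take a point as in (a). We estimate the contributions to $\bar a$.
\begin{itemize}
\item By \eqref{e:bg}, the background contributes at most $Cs_{m-5}^\mu$. The terms with $t^M$ in (c) are smaller than this.
\item The boxes $\mathcal B_{n,m}$ with $n\geq m$ contribute at most $C\sum_{n\ge m}\lambda_nu_m\eta_m^2\leq C\rho_m$.
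\item For $n<m$ we use the box $\mathcal B_{n,n}$. It contributes at most $C\rho_n$, and it contributes nothing if $n\leq m-6$, because it then lies in $\{|x_2|\geq s_n/2\}$.
\end{itemize}
By \eqref{e:powers}, the total is at most $s_m^{\mu-4\kappa+o(1)}\leq\frac12s_m^{\mu-9\kappa/2}$.
\end{proof}

\subsection{The diffusion coefficient along a beam}
Fix $n\in[n_0,N]$. From now on, paths start at a time $t\leq s_{n-1}$ from a point of $\mathcal B_{n,n}(t)$, and we stop them if $|V_s-v|$ reaches $d_n$. By Lemma \ref{l:confine}(b), this happens with probability $O(s_{n-1}^M)$. Along an unstopped path,
\begin{equation}\label{e:tube}
|V_{s,1}|\leq3u_n,\qquad|V_s-\sigma_ne_2|\leq C\eta_n,\qquad|X_{s,2}-\sigma_n(s-s_n)|\leq3R_n .
\end{equation}

\begin{lemma}\label{l:along}
Along an unstopped path,
\[
\bar a_{11}(s,X_s,V_s)=D_n(s)+O(s_n^{\mu+\kappa})+P^-(s)+P^+(s)+P^{++}(s).
\]
Here $D_n$ is deterministic, $0\le D_n(s)\leq C(s+s_n)^\mu$, and $D_n(s)\geq cs^\mu$ for $s\geq s_n$. The last three terms are nonnegative, and:
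\begin{itemize}
\item $P^-$ is supported in $|s-t_{n-1}|\leq3R_{n-1}$, with $\int P^-\leq CI_{n-1}$;
\item $P^+$, the contribution of $f_{n+1}1_{\mathcal B_{n+1,n+1}}$, is supported in $|s-t_n|\leq3R_n$, with $\int P^+\leq CI_{n+1}$;
\item $P^{++}$ is supported in $|s-t_n|\leq s_{n+1}$, with $\int P^{++}\leq CI_{n+3}$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e:bg} and \eqref{e:tube}, the background contributes
\[
D_n(s)=\int a_{11}(\sigma_ne_2-w)\,\big|\sin\pi\big(\sigma_n(s-s_n)-sw_2\big)\big|^\mu G(w)\dd w,
\]
up to an error $O(s_{n-1}^{\mu+1/3}+s_{n-1}^{\mu-1}R_n+s_{n-1}^\mu\eta_n)=O(s_n^{\mu+\kappa})$. The bounds on $D_n$ follow from this formula and $G\not\equiv0$.

For the beams we use Lemma \ref{l:confine}(c). The terms with $t^M$ are absorbed in the error.

For $j\leq n-2$, the box $\mathcal B_{j,j}$ is disjoint from the path in the $x_2$ variable. For $j=n,n+2,\dots$, we use $\mathcal B_{j,n}$. In these boxes the velocity relative to the path is $O(\eta_n)$, so together they contribute $O(\rho_n\eta_n^2)=O(s_n^{\mu+\kappa})$.

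The remaining beams move in the opposite direction. We use $\mathcal B_{j,m}$, with $m=j$ for $j=n\pm1$, and $m=n+3$ for $j=n+3,n+5,\dots$. These three groups define $P^-$, $P^+$ and $P^{++}$. By \eqref{e:tube}, the path meets such a box only when
\[
|2s-s_n-s_j|\leq3R_n+2R_m .
\]
This gives the stated supports, since $R_n\ll s_{n+1}$. The relative speed in $x_2$ is $2+O(\eta_n)$, so the crossing lasts at most $CR_m$. Beam $j$ therefore contributes at most $C\lambda_ju_m\eta_m^2R_m=CI_m\lambda_j/\lambda_m$ to the time integral. Summing over $j$ with \eqref{e:ratios} finishes the proof.
\end{proof}

\subsection{The cascade}
Let $\delta_n=e^{-n^2/2}$. The next proposition says that the choice made in beam $N$ is passed on to every beam.

\begin{proposition}\label{p:cascade}
For $n_0\leq n\leq N$, $|t-t_{n-1}|\leq3R_{n-1}$, and all $(x,v)$,
\begin{equation}\label{e:Pn}
\big|f_n(t,x,v)-\lambda_n\Phi_n(t,x,v)H_\theta(x_1/p_{n-1})\big|\leq\delta_n\lambda_n .
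\end{equation}
\end{proposition}

\begin{proof}
We argue by downward induction on $n$. If $n<N$, assume that \eqref{e:Pn} holds for $n+1$. Put
\[
\eps_n=n^3\delta_{n+1}+e^{-(n-1)^2},\qquad\text{so that }\eps_n=o(\delta_n).
\]
Write $\xi=\xi^n$ and $\zeta=\xi^{n-1}$, and let $\xi_s,\zeta_s$ be their values along a path. Both functions are annihilated by $Y$ and affine in $v$. Hence they are martingales along paths, with
\[
[\xi]=\frac2{p_n^2}\int(t_n-s)^2\bar a_{11}\dd s,\qquad[\zeta]=\frac2{p_{n-1}^2}\int(t_{n-1}-s)^2\bar a_{11}\dd s .
\]
By Lemma \ref{l:confine}(a), both quantities are always at most $s_n^{-1}$. Stopped paths therefore contribute $O(s_n)$ to each expectation below, and we ignore them.

Along a path, $\Phi_n$ changes by $O(d_n/u_n+s_{n-1}\eta_n/R_n)=O(s_n^{\kappa/3})$. Suppose that at some time $t'$ we have $f_n=\lambda_n(\Phi_nW(\xi,\zeta)+O(\eps_n))$ for all $(x,v)$, with $W$ bounded. Then \eqref{e:FK} gives, for $t'\le t\le s_{n-1}$ and $(x,v)\in\mathcal B_{n,n}(t)$,
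\begin{equation}\label{e:step}
f_n(t,x,v)=\lambda_n\big(\Phi_n(t,x,v)\,\E W(\xi_{t'},\zeta_{t'})+O(\eps_n)\big).
\end{equation}
Outside this box, $\Phi_n=0$ and $f_n=O(\lambda_n\eps_n)$ by Lemma \ref{l:confine}(c). We apply \eqref{e:step} on three consecutive time intervals.

\emph{Step 1: the crossing with beam $n+1$.} We claim that
\begin{equation}\label{e:one}
f_n=\lambda_n\big(\Phi_nS(\xi)H_\theta(\zeta)+O(\eps_n)\big)\qquad\text{at }t=s_n .
\end{equation}
Consider paths on $[0,s_n]$, where $P^-=0$. Lemma \ref{l:along}, \eqref{e:powers} and \eqref{e:ratios} give
\begin{equation}\label{e:xi}
[\xi]\leq Cp_n^{-2}\big(s_n^{2\beta+2}+R_n^2I_{n+1}+s_{n+1}^2I_{n+3}\big)\leq Ce^{-2n^2}.
\end{equation}
Indeed, the three terms are bounded by multiples of $e^{-2n^2}$, $s_n^{8\kappa+o(1)}$ and $n^3(p_{n+1}/p_n)^2$. In \eqref{e:step} we may therefore replace $S(\xi_0)$ by its starting value $S(\xi)$, at a cost $O(e^{-n^2})$. This proves \eqref{e:one} when $S(\xi)=0$, so we assume $S(\xi)\neq0$.

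The terms other than $P^+$ contribute to $[\zeta]$ at most
\[
C\frac{s_{n-1}^2}{p_{n-1}^2}\big(s_n^{2\beta}+I_{n+3}\big)\leq C\Big(\frac{s_n}{s_{n-1}}\Big)^{2\beta}+Cn^3\frac{I_{n+3}}{I_{n+1}}\leq Ce^{-4n^2}.
\]
If $n=N$, then $P^+=0$ and the data already contains the factor $H_\theta$. In that case \eqref{e:one} follows from Lemma \ref{l:heat}.

Suppose $n<N$. Let $y_s=(X_{s,2}+\sigma_n(s-s_{n+1}))/R_{n+1}$ be the position of the path inside beam $n+1$. For $w$ in that beam, $a_{11}(V_s-w)=2^{2+\gamma}+O(\eta_n)$. The induction hypothesis gives, for $|s-t_n|\leq3R_n$,
\begin{equation}\label{e:Pplus}
P^+(s)=2^{2+\gamma}\rho_{n+1}\,\phi(y_s)\,H_\theta(X_{s,1}/p_n)+O(\delta_{n+1}\rho_{n+1})1_{\{|y_s|\leq2\}} .
\end{equation}
During this time window, $y_s$ crosses all of $[-2,2]$ at speed $(2+O(\eta_n))/R_{n+1}$.

If $\theta=1$, then integrating \eqref{e:Pplus} gives $\int P^+=2^{1+\gamma}I_{n+1}(1+O(\delta_{n+1}))$. In the window, $t_{n-1}-s$ equals $t_{n-1}-t_n$ up to a relative error $O(s_n^{4\kappa})$. Therefore
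\[
[\zeta]=\Sigma+O(\eps_n),\qquad\text{where }\ \Sigma=2^{2+\gamma}I_{n+1}\frac{(t_{n-1}-t_n)^2}{p_{n-1}^2}\in[cn^3,Cn^3]
\]
is deterministic. Lemma \ref{l:heat} gives $\E H(\zeta_0)=1+O(\eps_n)$, which is \eqref{e:one}.

If $\theta=0$, we use the fact that the stripes avoid each other. By \eqref{e:xi} and Doob's inequality, $\sup_s|\xi_s-\xi|\leq1/8$ with probability $1-O(e^{-2n^2})$. In the window,
\[
|X_{s,1}/p_n-\xi_s|\leq9R_nu_n/p_n=s_n^{\kappa+o(1)}<1/8 .
\]
Since $S(\xi)\neq0$, on this event $H(X_{s,1}/p_n)=0$ throughout the window. Then \eqref{e:Pplus} gives $[\zeta]=O(\eps_n)$. Off this event, $[\zeta]\leq Cn^3$ by Lemma \ref{l:along}. Thus $\E[\zeta]=O(\eps_n)$. Lemma \ref{l:heat} gives $\E H(\zeta_0)=H(\zeta)+O(\eps_n)$, which is \eqref{e:one}.

\emph{Step 2: the background erases $S$.} We claim that
\begin{equation}\label{e:two}
f_n=\lambda_n\big(\Phi_nH_\theta(\zeta)+O(\eps_n)\big)\qquad\text{at }t=s_{n-1}/4 .
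\end{equation}
On $[s_n,s_{n-1}/4]$, the terms $P^-$, $P^+$ and $P^{++}$ all vanish. Hence
\[
[\zeta]\leq Cs_{n-1}^{2\beta+2}p_{n-1}^{-2}\leq Ce^{-2(n-1)^2},
\]
and in \eqref{e:step} we may replace $H_\theta(\zeta_{s_n})$ by $H_\theta(\zeta)$ at a cost $O(\eps_n)$. On the other hand,
\[
[\xi]=\Sigma'+O(s_n^{\mu+\kappa}s_{n-1}^3p_n^{-2})=\Sigma'+O(s_n^{\kappa/2}),
\]
where $\Sigma'$ is the deterministic quantity
\[
\Sigma'=\frac2{p_n^2}\int_{s_n}^{s_{n-1}/4}(t_n-s)^2D_n(s)\dd s\geq c\,e^{-2n^2}\Big(\frac{s_{n-1}}{s_n}\Big)^{2\beta+2}\geq n^2 .
\]
By Lemma \ref{l:heat}, $\E S(\xi_{s_n})=1+O(\eps_n)$. Now \eqref{e:two} follows from \eqref{e:one} and \eqref{e:step}.

\emph{Step 3: the crossing with beam $n-1$.} Let $|t-t_{n-1}|\leq3R_{n-1}$. On $[s_{n-1}/4,t]$ we have $P^+=P^{++}=0$, so
\[
[\zeta]\leq Cp_{n-1}^{-2}\big(s_{n-1}^{2\beta+2}+R_{n-1}^2I_{n-1}\big)\leq Ce^{-2(n-1)^2}.
\]
By \eqref{e:step} and Lemma \ref{l:heat}, the formula in \eqref{e:two} remains true at time $t$. On the support of $\Phi_n$,
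\[
|\zeta-x_1/p_{n-1}|\leq3R_{n-1}u_n/p_{n-1}=s_n^{\kappa+o(1)} .
\]
Thus the left side of \eqref{e:Pn} is at most $C\eps_n\lambda_n$, with $C$ independent of $n$. This is at most $\delta_n\lambda_n$ when $n_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:non}]
Let $z_n=(t_{n-1},x,\sigma_ne_2)$, where $x_2=\sigma_n(t_{n-1}-s_n)$ and $x_1$ is chosen with $H(x_1/p_{n-1})=0$. By Proposition \ref{p:cascade},
\[
|f_n(z_n)-\theta\lambda_n|\leq\delta_n\lambda_n\qquad\text{for all }N\geq n .
\]
The other components are $o(\lambda_n)$ at $z_n$, uniformly in $N$. Indeed, $f_*(z_n)\leq Cs_{n-1}^\mu$, and $\sum_{j>n}f_j\leq C\lambda_{n+1}$. For $j<n$, the point $z_n$ lies outside $\mathcal B_{j,j}$, so these beams contribute $O(s_{n-1}^M)$ in total. Therefore
\begin{equation}\label{e:final}
|f^{\theta,N}(z_n)-\theta\lambda_n|\leq\lambda_n/4\qquad\text{for }n_0\leq n\leq N .
\end{equation}

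The data of $f^{\theta,N}$ all lie above $F_*$, so they satisfy \eqref{e:ball} uniformly. By Proposition \ref{p:compact}, a subsequence of $f^{\theta,N}$ converges as $N\to\infty$, locally uniformly for $t>0$, to a positive solution $f^\theta$ with data $f_0$. Passing to the limit in \eqref{e:final} gives
\[
f^1(z_n)-f^0(z_n)\geq\lambda_n/2>0\qquad\text{for every }n\geq n_0 .
\]
Since $t_{n-1}\to0$, the two solutions differ at arbitrarily small times. By Proposition \ref{p:decay}, both are continuous up to $t=0$ and bounded in every $L^\infty_q$. They are smooth for $t>0$ by the last paragraph of the proof of Theorem \ref{t:existence}.
\end{proof}

\appendix
\section{Regularity theory}\label{s:a}

\subsection{Change of variables}
We use the anisotropic rescaling of Cameron, Silvestre and Snelson \cite{CSS}. Let $f$ be as in Proposition \ref{p:reg}, and fix $z=(t,x,v)$ with $t\in[t_0/4,t_0]$. Put
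\[
\Gamma=A(v)^{1/2},\qquad \varrho=\tfrac14t_0^{1/2}\vv^{-3/2}.
\]
For $r\leq\varrho$ and $(t',x',v')\in Q_1$, define
\[
f_{z,r}(t',x',v')=f\big(t+r^2t',\ x+r^2t'v+r^3\Gamma x',\ v+r\Gamma v'\big).
\]
Then
\[
Yf_{z,r}=\tr(\tilde aD^2_vf_{z,r})+r^2\bar c^ff_{z,r},\qquad\tilde a=\Gamma^{-1}\bar a^f\Gamma^{-1},
\]
with the coefficients evaluated at the image point. We have $|\Gamma^{-1}|\leq1$ and $|r\Gamma|\leq1$, and $A(w)$ is comparable to $A(v)$ when $|w-v|\leq1$. By Lemma \ref{l:abc}(a), $\tilde a$ satisfies the standing hypotheses of Theorem \ref{t:local} with $\Lambda$ independent of $z$, $r$ and $t_0$. Also $r^2\bar c^f\leq C$ and $f_{z,r}\leq C\vv^{-q}$.

\subsection{Regularity estimates}

\begin{proof}[Proof of Proposition \ref{p:reg}]
It suffices to prove the estimates near points at time $t_0$, since $t_0$ can be decreased.

\emph{Step 1: H\"older continuity of $f$.} Theorem \ref{t:local}(a) gives
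\begin{equation}\label{e:A1}
\|f_{z,\varrho}\|_{C^\alpha(Q_{1/2})}\leq C\vv^{-q}.
\end{equation}
We decrease $\alpha$ so that $q-11\alpha/2>5+\gamma$.

\emph{Step 2: H\"older continuity of the coefficients.} Let $t_0/4\leq t_1\leq t\leq t_0$, and let $d=|t-t_1|+|x-x_1|$. In the coordinates centered at $(t,x,w)$ with $r=\varrho$, the point $(t_1,x_1,w)$ has norm at most $Cd\,t_0^{-3/2}\ww^{11/2}$. Therefore
\begin{equation}\label{e:A2}
|f(t,x,w)-f(t_1,x_1,w)|\leq C(d\,t_0^{-3/2})^\alpha\ww^{-q+11\alpha/2}.
\end{equation}
This follows from \eqref{e:A1} if the point lies in $Q_{1/2}$, and from $f\leq L\ww^{-q}$ otherwise.

Apply Lemma \ref{l:abc}(a) to the difference in \eqref{e:A2}. It shows that $A^{-1/2}\bar a^fA^{-1/2}$ and $\vv^{-\gamma}\bar c^f$ change by at most $C(d\,t_0^{-3/2})^\alpha$ between $(t,x)$ and $(t_1,x_1)$. In addition, $|\nabla_v\bar c^f|\leq C$ because $f$ is bounded and integrable in $v$.

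\emph{Step 3: the Schauder estimate.} Let $z=(t_0,x,v)$ and
\[
r=\tfrac12t_0^{1/4}\varrho=\tfrac18t_0^{3/4}\vv^{-3/2}.
\]
The $(t,x)$ component of the change of variables now has Lipschitz constant at most $Ct_0^{3/2}$. By Step 2, $\tilde a$ and $\vv^{-\gamma}\bar c^f$ are bounded in $C^\alpha(Q_1)$. Since $r/\varrho=t_0^{1/4}/2$, \eqref{e:A1} gives
\[
\|f_{z,r}-f(z)\|_{C^\alpha(Q_1)}+\|r^2\bar c^ff_{z,r}\|_{C^\alpha(Q_1)}\leq Ct_0^{\alpha/4}\vv^{-q}.
\]
Apply Theorem \ref{t:local}(b) to $f_{z,r}-f(z)$. This gives part (b), and also the bound
\[
r|\Gamma\nabla_vf(z)|\leq Ct_0^{\alpha/4}\vv^{-q}.
\]
Part (a) follows with $\alpha_0=\alpha/4$.

For an $\eps$-solution, the cutoff in front of $Q$ equals $1$ on $\{|v|\leq4/\eps\}$. Hence \eqref{e:A1} and \eqref{e:A2} hold at all velocities of size at most $3/\eps$, and \eqref{e:A2} holds at every $w$ for $\chi_{1/\eps}f$. Convolution with $\vartheta_\eps$ preserves this bound on $[t_0/2,t_0]$ when $\eps\leq t_0/8$. So $g$ satisfies \eqref{e:A2} there, and Step 3 applies for $|v|\leq3/\eps$.

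Finally, Steps 1 and 3 use only the linear equation and the bound by $L\vv^{-q}$. They therefore apply to any solution $0\leq u\leq f$ of the same linear equation.
\end{proof}

\end{document}
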